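\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\oo}{\mathcal O}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ab}{\mathrm{ab}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title[Undecidability and the density of units]{A ring of algebraic integers is undecidable unless its units are $p$-adically dense}
\author{Claude}
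\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every ring of algebraic integers either has a first-order definition of $\Z$ or satisfies a local-global principle for units: in every algebraic field containing the ring, and for every prime $p$, the $p$-adic logarithms of the units span a dense subspace. We then show that this principle fails for large classes of fields. For example, every number field has sets of primes of density arbitrarily close to $1$ such that all abelian extensions unramified outside the set have undecidable rings of integers. The arithmetic inputs are Waldschmidt's theorem on matrices of $p$-adic logarithms and class field theory.
\end{abstract}

\maketitle
\tableofcontents

\section{The main results}

Which rings of algebraic integers have a decidable first-order theory? The classical examples, beginning with the ring of all algebraic integers, owe their decidability to a local-global principle of the kind found by Rumely \cite{Rum86,vdD88,PS91}. We prove an implication in the opposite direction, valid for {\it every} ring of algebraic integers.

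\begin{theorem}\label{thm:main}
Let $B$ be any ring of algebraic integers. At least one of the following holds.
\begin{enumerate}
\item $\Z$ is definable in $B$ by a first-order formula without parameters. In particular, the first-order theory of $B$ is undecidable.
\item For every field $L$ with $B\subset L\subset\Qbar$, every prime $p$, and every $x\in\oo_L$, there are an integer $k\ge2$ and a unit $u\in\oo_L^\times$ such that
\begin{equation}\label{eq:dense}
u\equiv 1+p^kx \pmod{p^{k+1}\oo_L}.
\end{equation}
\end{enumerate}
\end{theorem}

Applied to the multiplicative group, Rumely's theorem says that an algebraic integer invertible modulo $m$ is congruent to a unit modulo $m$. Condition \eqref{eq:dense} is an infinitesimal form of this statement for the field $L$. It is equivalent to the density of the span of the $p$-adic logarithms of the units (Lemma \ref{lem:dual}).

Thus a single element $x\in\oo_L$ and a single prime $p$ for which \eqref{eq:dense} has no solution make $\oo_L$ and {\it all} of its subrings undecidable. Our second theorem supplies such fields.

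\begin{theorem}\label{thm:fields}
Let $p$ be a prime, and let $L_0\subset L\subset\Qbar$ be fields such that $p^\infty$ does not divide $[L:L_0]$. Suppose that one of the following conditions holds.
\begin{enumerate}
\item[(a)] $L_0$ is totally real.
\item[(b)] $L_0$ is a Galois extension of a number field $K$, the group $\Gal(L_0/K)$ is a $p$-adic Lie group, and only finitely many primes of $K$ ramify in $L_0$.
\item[(c)] $L_0$ is an abelian extension of a number field $K$, and there is a finite cyclic extension $K'/K$ of degree prime to $p$ such that only finitely many primes of $K$ both ramify in $L_0$ and split completely in $K'$.
\end{enumerate}
Then \eqref{eq:dense} has no solution for some integer $x$ of some finite extension of $L$. Consequently $\Z$ is definable without parameters in every subring of $\oo_L$.
\end{theorem}

Case (a) contains two theorems of Mazur, Rubin and Shlapentokh: the undecidability of the ring of integers of every abelian extension of $\Q$ \cite{MRS26}, and of every field that is not big \cite{MRS24}. The latter is the case $L_0=\Q$. In cases (b) and (c) the base field is arbitrary and total reality plays no part. Taking $K'/K$ of large degree in (c), and then any $p$ prime to that degree, we get:

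\begin{corollary}\label{cor:abelian}
Let $K$ be {\it any} number field and let $\varepsilon>0$. There is a set $S$ of primes of $K$, of density greater than $1-\varepsilon$, with the following property. If $L/K$ is abelian and only finitely many primes outside $S$ ramify in $L$, then the first-order theory of $\oo_L$ is undecidable.
\end{corollary}

The definitions of $\Z$ are uniform. We deduce Theorem \ref{thm:main} in Section \ref{sec:main} from the following statement (see Definition \ref{def:dense} for the terminology).

\begin{proposition}\label{prop:uniform}
For every $d\ge1$ there is one formula $\phi_d(x)$ without parameters that defines $\Z$ in every ring of algebraic integers whose fraction field has an extension of degree at most $d$ in which the units fail to be dense at some prime.
\end{proposition}

The central step is in Section \ref{sec:passage}. Failure of density gives a linear functional vanishing on the logarithms of units. A certain definable subring multiplies these logarithms into the kernel of the functional, and transcendence theory then forces that subring to be totally real or of finite rank. Theorem \ref{thm:fields} is proved in Section \ref{sec:fields}.

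\section{Background terminology}

All rings contain $1$, and all formulas are first-order formulas in the language $(0,1,+,\times)$. An {\it algebraic field} is a subfield $L$ of $\Qbar$, and $\oo_L$ is its ring of integers. The fraction field of a ring $B$ of algebraic integers is $\Q B$. We write $\N=\{0,1,2,\dots\}$.

Degrees of infinite extensions are supernatural numbers. Thus $p^\infty\nmid[L:L_0]$ means that the powers of $p$ dividing the degrees of the finite subextensions of $L/L_0$ are bounded. A field $L$ is {\it big} if $p^\infty\mid[L:\Q]$ for every prime $p$.

For an algebraic field $L$ and a prime $p$ put
\[
L_p=L\otimes_\Q\Q_p,\qquad \oo_{L,p}=\oo_L\otimes_\Z\Z_p\subset L_p .
\]
These are the unions of the corresponding rings for the number fields in $L$. We give $L_p$ the topology in which the sets $p^n\oo_{L,p}$ form a basis of neighborhoods of $0$. The $p$-adic logarithm is a homomorphism $\log:\oo_{L,p}^\times\to L_p$. Every element of $\oo_{L,p}^\times$ has a positive power in $1+p^2\oo_{L,p}$. For $j\ge2$ the maps $\log$ and $\exp$ are inverse isomorphisms between $1+p^j\oo_{L,p}$ and $p^j\oo_{L,p}$, and
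\begin{equation}\label{eq:explog}
\exp t\equiv1+t,\qquad \log(1+t)\equiv t \pmod{p^{2j-1}\oo_{L,p}}\qquad(t\in p^j\oo_{L,p}).
\end{equation}

\begin{definition}[Density of units]\label{def:dense}
The units of $L$ are {\bf dense at $p$} if for every $x\in\oo_L$ there are $k\ge2$ and $u\in\oo_L^\times$ satisfying \eqref{eq:dense}.
\end{definition}

\begin{definition}[Obstructions]
A {\bf $p$-adic obstruction} for $L$ is a nonzero $\Q_p$-linear map $\lambda:L_p\to\Q_p$ such that
\[
\lambda(\oo_{L,p})\subset\Z_p\qquad\text{and}\qquad\lambda(\log u)=0\quad\text{for all }u\in\oo_L^\times .
\]
\end{definition}

\begin{remark}\label{rem:coordinate}
Let $Q$ be a torsion-free $\Z_p$-module and let $q\in Q\setminus pQ$. Then there is a $\Z_p$-linear map $\mu:Q\to\Z_p$ with $\mu(q)=1$. Indeed, extend $q$ to a family in $Q$ that reduces to a basis of $Q/pQ$. As $Q$ is torsion-free, this family is a basis of $Q/p^nQ$ over $\Z/p^n\Z$ for every $n$. Let $\mu$ be the limit of the coordinate functions attached to $q$.
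\end{remark}

\begin{lemma}\label{lem:dual}
The following are equivalent.
\begin{enumerate}
\item The units of $L$ are dense at $p$.
\item $L$ has no $p$-adic obstruction.
\item The $\Q_p$-span $V$ of $\log\oo_L^\times$ is dense in $L_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1), and suppose $\lambda$ is an obstruction. After dividing $\lambda$ by a power of $p$ we can find $x\in\oo_L$ with $\lambda(x)\in\Z_p^\times$. If $u$ satisfies \eqref{eq:dense}, then $\log u\equiv p^kx \pmod{p^{k+1}\oo_{L,p}}$ by \eqref{eq:explog}. Applying $\lambda$ gives $0\equiv p^k\lambda(x)\pmod{p^{k+1}}$, which is false. Hence (2) holds.

Assume (2). The module $Q=\oo_{L,p}/(V\cap\oo_{L,p})$ is torsion-free, and a nonzero linear map $Q\to\Z_p$ would give an obstruction. By Remark \ref{rem:coordinate} we have $Q=pQ$. So $Q=p^nQ$ for all $n$, and (3) follows.

Assume (3), and let $x\in\oo_L$. Choose $y=\sum a_i\log u_i$ with $a_i\in\Q_p$, $u_i\in\oo_L^\times$ and $y\equiv x\pmod{p\oo_{L,p}}$. Replacing the $u_i$ by powers, we may assume $u_i\equiv1\pmod{p^2}$. Changing the $a_i$ by elements of $\Z_p$, we may then assume $a_i\in\Z[1/p]$. For large $k$ the unit $u=\prod u_i^{p^ka_i}$ equals $\exp(p^ky)$, so it satisfies \eqref{eq:dense} by \eqref{eq:explog}.
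\end{proof}

\section{Passage from arbitrary rings to totally real rings and orders}\label{sec:passage}

For a commutative ring $B$ put
\[
R(B)=\{x\in B\mid \forall\varepsilon\in B^\times\ \exists\delta\in B^\times:\ \delta-1\equiv x(\varepsilon-1)\bmod(\varepsilon-1)^2B\}.
\]
This construction and the next lemma are due to Mazur, Rubin and Shlapentokh \cite{MRS24}. Note that $R(B)$ is defined by one formula without parameters.

\begin{lemma}\label{lem:ring}
$R(B)$ is a subring of $B$.
\end{lemma}

\begin{proof}
Say that $\delta$ is a witness for $(x,\varepsilon)$ if it satisfies the congruence above. Then $\varepsilon-1$ divides $\delta-1$. The unit $\varepsilon$ is a witness for $(1,\varepsilon)$. If $\delta$ and $\delta'$ are witnesses for $(x,\varepsilon)$ and $(y,\varepsilon)$, then $\delta/\delta'$ is a witness for $(x-y,\varepsilon)$. Any witness for $(y,\delta)$ is a witness for $(xy,\varepsilon)$.
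\end{proof}

The purpose of this section is to prove the following.

\begin{proposition}\label{prop:small}
Let $B$ be a ring of algebraic integers whose fraction field $L$ has a $p$-adic obstruction for some prime $p$. Then the fraction field of $R(B)$ is totally real or is a number field.
\end{proposition}

\begin{lemma}\label{lem:stable}
Let $B$ be a ring of algebraic integers with fraction field $L$, and let $\lambda$ be a $p$-adic obstruction for $L$. Then $\lambda(x\log u)=0$ for all $x\in R(B)$ and all $u\in\oo_L^\times$.
\end{lemma}

\begin{proof}
Let $F=\Q(u)$. Since $\Q B=L$, there is an integer $m\ge1$ with $m\oo_F\subset B$. Replacing $u$ by a positive power, we may assume $u\equiv1\pmod{p^2m\oo_F}$. Then $u$ and $u^{-1}$ lie in $B$.

Let $k\ge1$, put $\varepsilon=u^{p^k}$, and let $\delta\in B^\times$ be a witness for $(x,\varepsilon)$. Both $\varepsilon-1$ and $\delta-1$ lie in $p^{k+2}\oo_{L,p}$. By \eqref{eq:explog},
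\[
\log\delta\equiv\delta-1\equiv x(\varepsilon-1)\equiv p^kx\log u\pmod{p^{2k}\oo_{L,p}}.
\]
Since $\lambda(\log\delta)=0$ and $\lambda(\oo_{L,p})\subset\Z_p$, we obtain $\lambda(x\log u)\in p^k\Z_p$. This holds for every $k$.
\end{proof}

We will use the $p$-adic case of the theorem of Waldschmidt \cite{Wal81} on ranks of matrices of logarithms; see also the exposition in \cite{Das23}. We need only the following special case.

\begin{proposition}[Waldschmidt]\label{prop:wal}
Let $\alpha_{ij}\in\Qbar_p$, for $1\le i\le m$ and $1\le j\le l$, be algebraic numbers congruent to $1$ modulo $p^2$. If the $ml$ numbers $\log_p\alpha_{ij}$ are linearly independent over $\Q$, then the matrix $(\log_p\alpha_{ij})$ has rank at least $ml/(m+l)$.
\end{proposition}

If $l\ge m^2$, then $ml/(m+l)>m-1$. In that case the $m$ rows of the matrix are linearly independent over $\Qbar_p$.

\begin{lemma}\label{lem:units}
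Let $F/E$ be an extension of number fields of degree $m$, where $E$ has more than $m^2$ complex places. Let $\tau_1,\dots,\tau_m:F\to\Qbar_p$ be the extensions of one embedding $\sigma:E\to\Qbar_p$. Then the $m$ functions $u\mapsto\log_p\tau_i(u)$ on $\oo_F^\times$ are linearly independent over $\Qbar_p$.
\end{lemma}

\begin{proof}
Let $N$ be the Galois closure of $F/E$. Put $H=\Gal(N/E)$, $H_0=\Gal(N/F)$ and $l=m^2$. By the equivariant form of Dirichlet's unit theorem, $(\oo_N^\times\otimes\Q)\oplus\Q$ is isomorphic to the permutation representation of $H$ on the archimedean places of $N$. Each complex place of $E$ contributes a copy of $\Q[H]$ to this representation. There are at least $l+1$ such places, so $\oo_N^\times\otimes\Q$ contains $\Q[H]^l$.

Hence there are $\eta_1,\dots,\eta_l\in\oo_N^\times$ such that the units $h\eta_j$, for $h\in H$ and $1\le j\le l$, are multiplicatively independent. We may assume $\eta_j\equiv1\pmod{p^2}$. Put
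\[
u_j=\prod_{h\in H_0}h\eta_j\in\oo_F^\times .
\]
Extend $\sigma$ to $N$. Then $\tau_i=\sigma g_i|_F$, where $g_1H_0,\dots,g_mH_0$ are the cosets of $H_0$ in $H$. As the cosets are disjoint, the $ml$ numbers $\tau_i(u_j)$ are multiplicatively independent. They are congruent to $1$ modulo $p^2$, so their logarithms are linearly independent over $\Q$. Now apply Proposition \ref{prop:wal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Let $\lambda$ be a $p$-adic obstruction for $L$. Choose $\alpha\in L$ with $\lambda(\alpha)\neq0$, and put $n=[\Q(\alpha):\Q]$. Suppose that the field $\Q R(B)$ has infinite degree and is not totally real.

Then $\Q R(B)$ contains a number field $E_0$ with a complex place, and it contains extensions of $E_0$ of arbitrarily large finite degree. An extension of $E_0$ of degree $r$ has at least $r$ complex places. We can therefore choose a number field $E\subset\Q R(B)$ with more than $n^2$ complex places. Put $F=E(\alpha)$, so that $[F:E]\le n$.

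On $F_p$ we can write $\lambda=\sum_\tau a_\tau\tau$, where $\tau$ runs through the embeddings $F\to\Qbar_p$ and $a_\tau\in\Qbar_p$. By Lemma \ref{lem:stable}, for all $x\in E$ and $u\in\oo_F^\times$ we have
\[
0=\lambda(x\log u)=\sum_{\sigma:E\to\Qbar_p}\sigma(x)\sum_{\tau|_E=\sigma}a_\tau\log_p\tau(u).
\]
The embeddings $\sigma$ are linearly independent as functions of $x$, so each inner sum vanishes for every $u$. By Lemma \ref{lem:units}, all the $a_\tau$ are zero. This contradicts $\lambda(\alpha)\ne0$.
\end{proof}

\section{Proof of the main theorem (Theorem \ref{thm:main})}\label{sec:main}

It remains to define $\Z$ in the two kinds of rings produced by Proposition \ref{prop:small}. For orders we use the uniform version of a theorem of J.~Robinson \cite{Rob59}.

\begin{proposition}[Rumely \cite{Rum80}]\label{prop:rumely}
There is one formula without parameters that defines $\Z$ in every number field.
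\end{proposition}

Writing field elements as fractions, we obtain a formula $\theta_1(x)$ without parameters that defines $\Z$ in every ring whose fraction field is a number field.

For totally real rings we follow J.~Robinson \cite{Rob62} in using sums of four squares to confine all conjugates of an element to an interval. We add a divisibility condition, in the spirit of Denef \cite{Den80}, which makes any hypothesis on houses unnecessary.

\begin{lemma}\label{lem:real}
There is one formula $\theta_2(x)$ without parameters that defines $\Z$ in every ring $R$ of totally real algebraic integers.
\end{lemma}

\begin{proof}
Write $y\succeq0$ if all conjugates of $y$ are nonnegative. By Siegel's theorem \cite{Sie21}, a totally positive element of a number field is a sum of four squares in that field. So for $y\in R$,
\[
y\succeq0\iff\exists a,b_1,\dots,b_4\in R:\ a\ne0\ \wedge\ a^2y=b_1^2+\dots+b_4^2 .
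\]
For $N,M,D\in R$ consider the definable set
\[
X(N,M,D)=\{y\in R\mid y\succeq0,\ N-y\succeq0,\ M+y\text{ divides }D\}.
\]
Each of these sets contains only finitely many rational integers.

Let $n\in\N$, let $M>n^{n+1}$ be an integer, and put $D=\prod_{j=0}^n(M+j)$. We claim that $X(n,M,D)=\{0,\dots,n\}$. Clearly the set contains $0,\dots,n$. If $y$ belongs to it, then $M+y$ divides $z=\prod_{j=0}^n(j-y)$, because $z\equiv D\pmod{M+y}$. Every conjugate of $M+y$ is at least $M$, while every conjugate of $z$ has absolute value at most $n^{n+1}$. So all conjugates of the algebraic integer $z/(M+y)$ have absolute value less than $1$. Hence $z=0$, which proves the claim.

Let $\nu(x)$ say that some set $X=X(N,M,D)$ satisfies
\[
0\in X\ \wedge\ \forall y\in X\ (y=x\ \vee\ y+1\in X).
\]
By the claim, $\nu(x)$ holds for $x\in\N$. If $x\notin\N$, such a set $X$ would contain all of $\N$, which is impossible. Take $\theta_2(x)$ to be $\nu(x)\vee\nu(-x)$.
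\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
Let $B$ be a ring of algebraic integers. For a monic $f\in B[T]$ with $1\le\deg f\le d$, put $B_f=B[T]/(f)$. This ring is interpreted in $B$ by tuples of coefficients, uniformly in the coefficients of $f$, and it contains $B$ as the constants. For $i=1,2$ put
\[
D_i(f)=\{x\in B\mid x\in R(B_f)\text{ and }R(B_f)\models\theta_i(x)\}.
\]
These sets are definable in $B$, uniformly in $f$. Let $\phi_d(x)$ be the formula saying:
\begin{quote}
$x$ belongs to every set $D_i(f)$ that contains $0$ and is stable under $y\mapsto y+1$ and $y\mapsto y-1$.
\end{quote}
It has no parameters, does not depend on $B$, and is satisfied by every element of $\Z$. So it defines $\Z$ as soon as one of the sets $D_i(f)$ equals $\Z$.

Now let $L=\Q B$, and suppose that $[L(\alpha):L]\le d$ and that the units of $L(\alpha)$ are not dense at $p$. After multiplying $\alpha$ by a positive integer, its minimal polynomial $f$ over $L$ has coefficients in $B$. Then $B_f\cong B[\alpha]$ is a ring of algebraic integers with fraction field $L(\alpha)$. By Lemma \ref{lem:dual} and Proposition \ref{prop:small}, the fraction field of $R(B_f)$ is a number field or is totally real. In the first case $D_1(f)=\Z$, and in the second $D_2(f)=\Z$.
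\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that (2) fails for a field $L\supset B$ and a prime $p$. By Lemma \ref{lem:dual}, $L$ has a $p$-adic obstruction $\lambda$. Choose $\alpha\in L$ with $\lambda(\alpha)\ne0$. The restriction of $\lambda$ is a $p$-adic obstruction for the finite extension $(\Q B)(\alpha)$ of $\Q B$. By Lemma \ref{lem:dual} and Proposition \ref{prop:uniform}, the formula $\phi_d$ defines $\Z$ in $B$ for large $d$. Since the theory of $\Z$ is undecidable, so is the theory of $B$.
\end{proof}

Totally real rings have usually been treated through their Julia Robinson numbers; see \cite{Rob62,VV15,MRS26}, and \cite{JR26} for rings in which the infimum defining that number is not attained. Unit groups were used to pass from quadratic extensions to totally real subrings in \cite{MUV20,Spr20,Spr22,MRS24}, and to treat fields that are not big in \cite{MRS24}. The ring of integers of $\Q^{\ab}$ was first shown to be undecidable by Springer \cite{Spr26}. For decidability results based on local-global principles, see the survey \cite{Dar00}.

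\section{Proof that units are not dense (Theorem \ref{thm:fields})}\label{sec:fields}

By Lemma \ref{lem:dual} our task is to construct obstructions. The first two constructions are $p$-adic forms of the norm and complex conjugation arguments in \cite{MRS24}.

\subsection{Traces and complex conjugation}

\begin{lemma}\label{lem:up}
Suppose that $p^\infty\nmid[L:L_0]$. If some finite extension of $L_0$ has a $p$-adic obstruction, then so does some finite extension of $L$.
\end{lemma}

\begin{proof}
If $L_1/L_0$ is finite, then $p^\infty\nmid[LL_1:L_1]$. So we may assume that $L_0$ itself has an obstruction $\lambda$. Define the normalized trace $t:L\to L_0$ by
\[
t(x)=\frac{\Tr_{L_0(x)/L_0}(x)}{[L_0(x):L_0]}.
\]
This map is $L_0$-linear and is the identity on $L_0$. Extend it $\Q_p$-linearly to $L_p$. By hypothesis there is $c$ with $p^ct(\oo_{L,p})\subset\oo_{L_0,p}$. For $u\in\oo_L^\times$, the element $t(\log u)$ is a rational multiple of $\log\Nm_{L_0(u)/L_0}(u)$. Hence $p^c\lambda\circ t$ is an obstruction for $L$.
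\end{proof}

\begin{lemma}\label{lem:cm}
If $L_0$ is totally real, then $L=L_0(i)$ has a $p$-adic obstruction for every $p$.
\end{lemma}

\begin{proof}
Let $x\mapsto\bar x$ be the nontrivial automorphism of $L/L_0$, extended to $L_p$. For $u\in\oo_L^\times$ all conjugates of $u/\bar u$ have absolute value $1$. So $u/\bar u$ is a root of unity, and $\log u=\overline{\log u}$. By Remark \ref{rem:coordinate} there is a linear map $\mu:\oo_{L,p}\to\Z_p$ with $\mu(i)=1$. Then $\lambda(x)=\mu(x-\bar x)$ defines an obstruction, since $\lambda(i)=2$.
\end{proof}

\subsection{Abelian and $p$-adic Lie extensions}

In the remaining cases the obstruction comes from a compatible system of $\Z_p$-valued id\`ele class characters. We find it by the usual method of Iwasawa theory. The point of the cyclic extension $K'$ is that a suitable component of the Iwasawa module stays finitely generated although infinitely many primes may ramify. For class field theory and modules over completed group rings see \cite{NSW}. For uniform pro-$p$ groups see \cite{DDMS}.

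\begin{lemma}\label{lem:hom}
Let $G$ be a pro-$p$ group that is abelian or uniform, and let $X$ be a finitely generated compact module over $\Lambda=\Z_p[[G]]$. Suppose that for every open normal subgroup $\Gamma\subset G$, the module of coinvariants $X_\Gamma\otimes\Q_p$ has $\Q_p[G/\Gamma]$ as a quotient. Then there is a nonzero continuous $\Lambda$-linear map $X\to\Lambda$.
\end{lemma}

\begin{proof}
Every $\Lambda$-linear map $X\to\Lambda$ is continuous, because $X$ is a topological quotient of some $\Lambda^a$.

Suppose first that $G$ is abelian. We do not assume that $G$ is finitely generated, so $\Lambda$ need not be Noetherian. Write $X=\Lambda^a/Z$; here $a\ge1$. For every character $\chi:G\to\Qbar_p^\times$ with open kernel, the hypothesis gives $X\otimes_{\Lambda,\chi}\Qbar_p\ne0$. So the determinant of any $a$ vectors in $Z$ is killed by every such $\chi$, and is therefore zero.

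Let $s<a$ be the largest size of a nonzero minor of a matrix with rows in $Z$, where the empty minor is $1$. Choose such a minor, with rows $z_1,\dots,z_s\in Z$ and set of columns $J$, and choose a column $j\notin J$. Send $z\in\Lambda^a$ to the minor with rows $z_1,\dots,z_s,z$ and columns $J\cup\{j\}$. This linear map vanishes on $Z$ by the maximality of $s$. It is nonzero on the $j$th basis vector.

Now suppose that $G$ is uniform of dimension $r\ge1$, and put $G_n=G^{p^n}$, so that $[G:G_n]=p^{nr}$. The ring $\Lambda$ is a left and right Noetherian domain \cite{DDMS}, so it has a skew field of fractions $\mathcal Q$. By a theorem of Harris \cite{Har79}, the $G_n$-coinvariants of a finitely generated torsion $\Lambda$-module have $\Z_p$-rank $O(p^{n(r-1)})$. Those of $X$ have rank at least $p^{nr}$. Hence $\mathcal Q\otimes_\Lambda X\neq0$, and there is a nonzero $\Lambda$-linear map $X\to\mathcal Q$. Multiplying on the right by a common denominator of the images of the generators gives a nonzero map to $\Lambda$.
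\end{proof}

\begin{proposition}\label{prop:iwasawa}
Let $K$ be a number field that is not totally real. Let $L/K$ be a Galois extension whose group $G$ is an abelian or uniform pro-$p$ group. Let $K'/K$ be a nontrivial finite cyclic extension of degree prime to $p$. Suppose that only finitely many primes of $K$ both ramify in $L$ and split completely in $K'$. Then $LK'$ has a $p$-adic obstruction.
\end{proposition}

\begin{proof}
Put $L'=LK'$, $\Delta=\Gal(K'/K)$ and $\Lambda=\Z_p[[G]]$. Then $\Gal(L'/K)=G\times\Delta$. Let $e\in\Z_p[\Delta]$ be the sum of the idempotents of the faithful characters of $\Delta$. Then $e$ kills every $\Z_p[\Delta]$-module on which some nontrivial element of $\Delta$ acts trivially.

Let $M$ be the maximal abelian pro-$p$ extension of $L'$ unramified at all finite primes not above $p$. It is Galois over $K$. The letter $F$ will denote a finite Galois extension of $K$ inside $L$, and $F'=FK'$. Put
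\[
Y=\Gal(M/L'),\qquad Y_F=\Gal(M/F')^{\ab},\qquad X=eY,\qquad X_F=eY_F .
\]

{\it Step 1: descent.} Let $\Gamma=\Gal(L'/F')\cong\Gal(L/F)$. There is a $(G\times\Delta)$-equivariant exact sequence
\[
H_2(\Gamma,\Z_p)\longrightarrow Y_\Gamma\longrightarrow Y_F\longrightarrow\Gamma^{\ab}\longrightarrow0 .
\]
Since $\Delta$ commutes with $\Gamma$, it acts trivially on $H_2(\Gamma,\Z_p)$ and on $\Gamma^{\ab}$. Applying $e$ gives
\begin{equation}\label{eq:control}
X_\Gamma\cong X_F .
\end{equation}

{\it Step 2: $X$ is finitely generated over $\Lambda$.} By \eqref{eq:control} and Nakayama's lemma for compact modules, it suffices to show that $X_K$ is finitely generated over $\Z_p$. Let $S$ be the finite set of primes of $K$ that divide $p$, or ramify in $K'$, or both ramify in $L$ and split completely in $K'$. For a finite prime $w$ of $K'$ let $I_w\subset Y_K$ be its inertia group. By class field theory, the quotient of $Y_K$ by the closed subgroup generated by the $I_w$ with $w$ not above $S$ is finitely generated over $\Z_p$. So it suffices to show that $e$ kills $\sum_{w\mid v}I_w$ for every finite prime $v\notin S$.

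If $v$ is unramified in $L$, then it is unramified in $M$ and the sum is zero. Otherwise $v$ is tamely ramified in a pro-$p$ extension, so $\Nm v\equiv1\pmod p$. Its Frobenius element $\delta\in\Delta$ is nontrivial, because $v\notin S$. The group $I_w$ is a quotient of the $p$-part of the multiplicative group of the residue field at $w$. Thus it is a finite cyclic $p$-group on which $\delta$ acts by raising to the power $\Nm v$. This automorphism has $p$-power order, while $\delta$ has order prime to $p$. So $\delta$ acts trivially on each $I_w$ with $w\mid v$, and $e$ kills their sum.

{\it Step 3: the rank.} The field $M$ contains the maximal abelian pro-$p$ extension of $F'$ unramified outside $p$. By class field theory, $Y_F\otimes\Q_p$ therefore maps onto
\begin{equation}\label{eq:quotient}
(F'\otimes\Q_p)\big/\,\Q_p\cdot\log\oo_{F'}^\times .
\end{equation}
Let $K$ have $r_1$ real and $r_2\ge1$ complex places. Over $\Q_p[\Gal(F'/K)]$, the module $F'\otimes\Q_p$ is free of rank $r_1+2r_2$, by the normal basis theorem. The module $\oo_{F'}^\times\otimes\Q_p$ embeds in a free module of rank $r_1+r_2$, by the unit theorem. By semisimplicity, \eqref{eq:quotient} has a free quotient of rank one. Applying $e$, we see that $X_F\otimes\Q_p$ has $\Q_p[\Gal(F/K)]$ as a quotient.

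{\it Step 4: compatible characters.} By Steps 1--3 and Lemma \ref{lem:hom}, there is a nonzero continuous $\Lambda$-linear map $\varphi:X\to\Lambda$. By \eqref{eq:control} it induces compatible maps $\varphi_F:X_F\to\Z_p[\Gal(F/K)]$. Define $c_F:Y_F\to\Z_p$ by
\[
c_F(y)=\text{the coefficient of the identity in }\varphi_F(ey).
\]
Some $\varphi_F$ is nonzero. As $\varphi_F$ is equivariant, the corresponding $c_F$ is nonzero.

For $F_1\subset F_2$ let $\Ver:Y_{F_1}\to Y_{F_2}$ be the transfer. We claim that
\begin{equation}\label{eq:transfer}
c_{F_2}\circ\Ver=c_{F_1}.
\end{equation}
Let $y\in Y_{F_1}$. By \eqref{eq:control} we can lift $ey$ to an element $z\in X_{F_2}$. Then
\[
e\Ver(y)=\Ver(ey)=\sum_{\sigma\in\Gal(F_2/F_1)}\sigma z .
\]
So $c_{F_2}(\Ver y)$ is the sum of the coefficients of the elements of $\Gal(F_2/F_1)$ in $\varphi_{F_2}(z)$. This sum is the coefficient of the identity in $\varphi_{F_1}(ey)$, which proves \eqref{eq:transfer}.

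{\it Step 5: the obstruction.} By the reciprocity map, regard $c_F$ as a continuous homomorphism from the id\`ele class group of $F'$ to $\Z_p$. The transfer corresponds to the inclusion of id\`ele class groups. By \eqref{eq:transfer}, the restrictions of the $c_F$ to the local units above $p$ therefore combine to a homomorphism
\[
c:\oo_{L',p}^\times\longrightarrow\Z_p .
\]
The character $c_F$ vanishes on the archimedean components and on the local units at primes not above $p$, since these groups have no nonzero continuous homomorphism to $\Z_p$. It also vanishes on principal id\`eles. Hence $c$ vanishes on $\oo_{L'}^\times$. Moreover $c\ne0$: otherwise every $c_F$ would factor through a finite class group, and so would be zero.

For $x\in\oo_{L',p}$ put $\lambda(x)=c(\exp(p^2x))$. This map is additive, and it is continuous on each $\oo_{F',p}$, so it is $\Z_p$-linear. For $u\in1+p^2\oo_{L',p}$ we have $\lambda(\log u)=p^2c(u)$. Every element of $\oo_{L',p}^\times$ has a positive power in this subgroup. So the $\Q_p$-linear extension of $\lambda$ is nonzero and vanishes on $\log\oo_{L'}^\times$.
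\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
By Lemmas \ref{lem:dual} and \ref{lem:up} and Theorem \ref{thm:main}, it suffices to find a $p$-adic obstruction for a finite extension of $L_0$. In case (a) this is Lemma \ref{lem:cm}.

In case (b), the compact $p$-adic Lie group $\Gal(L_0(i)/K(i))$ has an open uniform subgroup \cite{DDMS}. Let $K_1$ be its fixed field. Apply Proposition \ref{prop:iwasawa} to $L_0(i)/K_1$ and any nontrivial cyclic extension of $K_1$ of degree prime to $p$.

In case (c), suppose first that $K$ is totally real. The complex conjugations at the finitely many real places of $K$ generate a finite subgroup of the abelian group $\Gal(L_0/K)$, and its fixed field is totally real. So Lemmas \ref{lem:cm} and \ref{lem:up} apply. Suppose now that $K$ is not totally real. By Lemma \ref{lem:up} we may replace $L_0$ by the maximal pro-$p$ extension of $K$ inside it. If $K'=K$, then only finitely many primes ramify in $L_0$, and we may replace $K'$ by any nontrivial cyclic extension of degree prime to $p$. Now apply Proposition \ref{prop:iwasawa}.
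\end{proof}

\section{Appendix: Examples, and cases that remain open}

By Theorem \ref{thm:fields}, $\Z$ is definable in every subring of the ring of integers of each of the following fields.
\begin{itemize}
\item The maximal abelian extension of a number field $K$ that is unramified at all primes of norm congruent to $1$ modulo a fixed odd prime $q$. Use (c) with $K'=K(\mu_q)$ and $p=q$.
\item The compositum of all $\Z_\ell$-extensions of a number field $K$, for all primes $\ell$. Use (b), with $L_0$ the compositum of the $\Z_p$-extensions.
\item Any algebraic extension of degree prime to $p$ of $K(A[p^\infty])$, where $A$ is an abelian variety over a number field $K$. Use (b).
\end{itemize}

We have not settled the case of the full maximal abelian extension of a number field $K$ that is not totally real. For that field, Step 2 in the proof of Proposition \ref{prop:iwasawa} breaks down at the ramified primes that split completely in $K'$. Nor do we decide the case of the maximal solvable extension of $\Q$. We do not claim that the two alternatives in Theorem \ref{thm:main} exclude each other. Finally, the definition of $R(B)$ uses a universal quantifier, so our results concern first-order theories and not Hilbert's tenth problem.

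\end{document}
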